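\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Strichartz estimates outside a convex obstacle]{On critical and endpoint Strichartz estimates for the Schr\"odinger equation outside a convex obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger equation outside a smooth compact convex obstacle in $\RR^n$, $n\ge2$, with Dirichlet or Neumann boundary conditions. We prove that the Euclidean Strichartz estimates hold globally in time and with no loss of derivatives, including the Keel--Tao endpoint. The curvature of the boundary is allowed to vanish. Among connected obstacles, convexity is also necessary. The proof uses tangential wave packets to reduce to a one dimensional equation with a time dependent linear potential, which is then treated by complex scaling.
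\end{abstract}
\maketitle

\section{Introduction}
Let $\K\subset\RR^n$, $n\ge2$, be the closure of a bounded open set with smooth boundary $\Sigma$, and let $\Omega=\RR^n\setminus\K$. We study the solution $u=e^{it\Delta}f$ of
\begin{equation}\label{eq}
(i\partial_t+\Delta)u=0\ \text{ in }\RR\times\Omega,\qquad u(0,\cdot)=f,
\end{equation}
under one of the boundary conditions
\begin{equation}\label{bc}
u|_\Sigma=0\qquad\text{or}\qquad \partial_\nu u|_\Sigma=0 .
\end{equation}
The scale invariant Strichartz estimates are the inequalities
\begin{equation}\label{str}
\|u\|_{L^p(\RR;L^q(\Omega))}\lesssim\|f\|_{H^s(\Omega)},
\end{equation}
where $H^s(\Omega)$ is the domain of $(1-\Delta)^{s/2}$ and
\begin{equation}\label{adm}
\frac2p+\frac nq=\frac n2-s,\qquad 2\le p\le\infty,\quad 2\le q<\infty,\quad s\ge0 .
\end{equation}
The pair $(p,q)$ is called \emph{critical} if $s=0$ and \emph{subcritical} if $s>0$. The critical estimates imply the others. In $\RR^n$ all of them hold, the endpoint $(2,\frac{2n}{n-2})$, $n\geq3$, being due to Keel and Tao \cite{KT}.

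Outside a nontrapping obstacle, local smoothing reduces the problem to waves of frequency $\lambda$ on time intervals of length $\lambda^{-1}$; see Staffilani--Tataru \cite{ST} and Burq--G\'erard--Tzvetkov \cite{BGText}. The remaining difficulty comes from waves that are almost tangent to $\Sigma$. For general nontrapping obstacles, Planchon--Vega \cite{PV} and Blair--Smith--Sogge \cite{BSS} obtained scale invariant estimates for part of the subcritical range.

More is known when $\K$ is \emph{strictly} convex, meaning that its second fundamental form is positive definite. For Dirichlet conditions, Ivanovici \cite{Iconv} proved the critical estimates with $p>2$ by means of the Melrose--Taylor parametrix. The dispersive estimate of Ivanovici and Lebeau \cite{IL} gives the Dirichlet endpoint when $n=3$, but they also show that this dispersive estimate fails outside a ball when $n\ge4$. For Neumann conditions, Blair \cite{B1} proved the subcritical estimates locally in time, and the critical ones with $p>2$ and an arbitrarily small loss of derivatives. His theorem assumes a refined local smoothing bound in thin collars of $\Sigma$, which was known for the ball \cite{Iball} and which he later established for all strictly convex obstacles \cite{B2}. Estimates without loss are also known outside several strictly convex obstacles, for Dirichlet conditions \cite{Laf}, and outside nontrapping polygons in the plane \cite{BMW}.

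Our main theorem removes the loss in \cite{B1,B2}, reaches the endpoint in every dimension $n\geq3$, and makes no assumption on the curvature beyond its sign.

\begin{theorem}\label{main}
Let $\K\subset\RR^n$, $n\ge2$, be a smooth compact convex obstacle, and impose either condition in \eqref{bc}. Then \eqref{str} holds for every triple satisfying \eqref{adm}. In particular, for $n\ge3$,
$$
\|e^{it\Delta}f\|_{L^2(\RR;L^{\frac{2n}{n-2}}(\Omega))}\lesssim\|f\|_{L^2(\Omega)} .
$$
\end{theorem}

As far as we know, the critical Neumann estimates and the Dirichlet endpoint for $n\ge4$ are new even for the ball. For general convex obstacles the critical estimates appear to be new under both boundary conditions. The inhomogeneous estimates follow from duality and the Christ--Kiselev lemma \cite{CK}, except for the double endpoint, which we do not address.

The hypothesis cannot be weakened. The next statement adapts the gallery mode example of Ivanovici \cite{Igal}.

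\begin{theorem}\label{nec}
Suppose the second fundamental form of $\K$ has a negative eigenvalue at some point. Then, under either condition in \eqref{bc}, the estimate \eqref{str} fails for every critical pair with $q>2$, even locally in time.
\end{theorem}

Thus a connected smooth obstacle satisfies the critical estimates if and only if it is convex. The preprint \cite{GT} announces endpoint estimates for generic nontrapping obstacles. We do not use it, and by Theorem \ref{nec} estimates without loss cannot hold for nonconvex ones.

The proof of Theorem \ref{main} uses neither a diffractive parametrix nor the refined smoothing bounds of \cite{B1}. We work in a single collar of width $\lambda^{-1/2}$. There a tangential wave packet transform, of the kind used in \cite{SS2,BSS,B1}, turns \eqref{eq} into a family of equations
$$
i\partial_tv+\partial_x^2v+\kappa(t)xv=0,\qquad x>0,
$$
one for each geodesic of $\Sigma$. Convexity gives $\kappa\ge0$, and our estimates for this model are uniform over all such $\kappa$. The main one, Proposition \ref{bdry}, bounds the integral of $\bar v\,\partial_xv$ over $x=0$ for solutions on the whole line. It is related to the trace estimates of Tataru \cite{Tat}, but needs no lower bound on the curvature.

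As in \cite{SS1,Iconv}, we write the solution as a free wave plus an outgoing wave. The outgoing wave is holomorphic in $x$, and Proposition \ref{bdry} controls it on complex rays. Rotating the normal variable in this way is the complex scaling of Harg\'e--Lebeau \cite{HL} and Sj\"ostrand--Zworski \cite{SZ}. It shows that the negative normal frequencies of the solution are those of a free wave, up to an error with parabolic regularity. Reversing time gives the same for the positive frequencies. Ionescu and Kenig \cite{IK} used such a splitting to reach the endpoint for sources on a hyperplane.

\subsection*{Notation}
We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $\K$, the exponents and fixed cutoff functions. We abbreviate $L^p([0,1];X)$ by $L^p_1X$, and put $D=-i\partial$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. A norm without a subscript is an $L^2$ norm. Inner products are linear in the first entry.

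\section{Strichartz estimates}
In this section $\K$ is convex and we prove Theorem \ref{main}. The two boundary conditions are treated together.

\subsection{Preliminary reductions}
The case $s>0$ follows from the case $s=0$ and the Sobolev inequality $\|h\|_{L^q}\lesssim\|(1-\Delta)^{s/2}h\|_{L^{q_0}}$, $\frac1{q_0}=\frac1q+\frac sn$, which is a consequence of the $L^1\to L^\infty$ bound for $e^{t(\Delta-1)}$ \cite{Var}. The pair $(\infty,2)$ is trivial. We therefore fix a critical pair with $q>2$ and set
$$
\vartheta=\frac12-\frac1q=\frac2{np}.
$$

We use three known estimates. The first two concern solutions of $(i\partial_t+\Delta)w=G$ on $\RR\times\RR^n$. By \cite{KT},
\begin{equation}\label{kt}
\|w\|_{L^\infty L^2\cap L^pL^q}\lesssim\|w(t_0)\|+\|G\|_{L^1L^2+L^{p'}L^{q'}} .
\end{equation}
If $w(t_0)=0$ and $\chi\in C_c^\infty(\RR^n)$, then also
\begin{equation}\label{ik}
\|\chi w\|_{L^2H^{1/2}}\lesssim\|G\|_{L^{p'}L^{q'}} .
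\end{equation}
For $p>2$ this follows from free local smoothing and \cite{CK}. For $p=2$ it goes back to \cite{IK}, and it can be seen as follows. Apply the Morawetz identity with weight $a=\langle\cdot\rangle$ to $\langle D\rangle^{-1/2}w$. Since $n\ge3$, we have $\nabla^2a\ge a^{-3}$ and $-\Delta^2a\gtrsim a^{-7}$. The operator $\langle D\rangle^{-1/2}(\nabla a\cdot D+D\cdot\nabla a)\langle D\rangle^{-1/2}$ has order zero, so it is bounded on $L^2$ and $L^q$. Hence \eqref{kt} controls the remaining terms of the identity. By duality, \eqref{ik} allows us to add to $G$ in \eqref{kt} a term in $L^2H^{-1/2}$ supported in a fixed ball.

The third estimate is local smoothing in $\Omega$. A convex obstacle is nontrapping. So for both boundary conditions
$$
\|\chi(\Delta+k^2\pm i0)^{-1}\chi\|_{L^2\to L^2}\lesssim k^{-1},\qquad k\ge1,
$$
by the work of Vainberg \cite{Vai} and Melrose--Sj\"ostrand \cite{MS}; see also \cite{BGText,BSW}. Suppose the spectral support of $f$ with respect to $\sqrt{-\Delta}$ lies in $[\lambda/2,2\lambda]$, $\lambda\geq2$. Then Kato's theory \cite{Kato} and elliptic regularity give, for every ball $B$ and every $j\geq0$,
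\begin{equation}\label{ls}
\lambda^{-j}\|\nabla^je^{it\Delta}f\|_{L^2(\RR\times(B\cap\Omega))}\lesssim\lambda^{-1/2}\|f\| .
\end{equation}
If the spectral support lies in a fixed bounded interval, the same holds with $\lambda=1$; see the appendix.

Let $\chi\in C_c^\infty(\RR^n)$ equal $1$ near $\K$. In both situations, \eqref{ls} bounds $[\Delta,\chi]u$ in $L^2H^{-1/2}$, so $(1-\chi)u$ satisfies the desired estimate. At bounded frequencies, $\chi u$ belongs to $L^2H^j\cap L^\infty H^j$ for all $j$, and hence to $L^pL^q$. For the high frequencies, note that a dyadic spectral decomposition $u=\sum u_\lambda$ is also a Littlewood--Paley decomposition in $t$. The vector valued Littlewood--Paley theorem \cite{BCP} and $2\le p,q<\infty$ then give
$$
\Big\|\sum u_\lambda\Big\|_{L^pL^q}^2\lesssim\sum\|u_\lambda\|_{L^pL^q}^2 .
$$
It thus suffices to estimate one $u_\lambda$, with $\lambda$ large, near $\Sigma$.

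Put $R=\lambda^{1/2}$, and dilate space by $R$ and time by $R^2$. This leaves the critical estimate unchanged. From now on $u$ is the dilated solution, normalized by $\|u(0)\|=1$, and the boundary is $\Sigma_R=R\Sigma$. The time frequencies of $u$ are at most $4R^2$. The collar and the time scale of interest now both have size one.

Let $y\in\Sigma_R$, and let $x$ be the signed distance to $\Sigma_R$, positive outside the obstacle. For a small $r_0>0$, $(y,x)$ are coordinates on $\{|x|\le5r_0R\}$. If $S=S(y/R)\ge0$ is the shape operator of $\Sigma$, the volume element is $J\,dy\,dx$ with $J=\det(I+xS/R)\approx1$. We have
\begin{equation}\label{Pdef}
\begin{gathered}
P:=J^{1/2}(i\partial_t+\Delta)J^{-1/2}=i\partial_t+\partial_x^2-L_x,\\
L_x=-\operatorname{div}A_x\nabla_y+R^{-2}c,\qquad A_x=(I+xS/R)^{-2}.
\end{gathered}
\end{equation}
Here $c$ is a smooth real function of $(y/R,x/R)$, and the divergence is that of $\Sigma_R$. Convexity enters the rest of the proof only through the first of the relations
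\begin{equation}\label{convex}
\partial_xA_x\le0,\qquad|\partial_x^2A_x|\lesssim R^{-2}.
\end{equation}

Let $\chi_0$ be a smooth function of $x/R$, equal to $1$ for $|x|\le r_0R$ and supported in $|x|<2r_0R$. Define
$$
\|h\|_{(N)}=\sum_{j\le N}R^{-j}\|\nabla^jh\|_{L^2(\{0<x<3r_0R\})},\qquad\Lambda=1-R^{-2}\Delta_{\Sigma_R}.
$$
The operators $P-(i\partial_t+\Delta)$ and $[P,\chi_0]$ are first order polynomials in $R^{-1}\partial$ with bounded coefficients. Likewise $[L_x,\Lambda]$ is a third order polynomial in $R^{-1}\partial_y$ with bounded coefficients. We also have
\begin{equation}\label{sumk}
\sum_{k\in\mathbb Z}\ \sup_{k\le t\le k+1}\|u(t)\|_{(3)}^2\lesssim1 .
\end{equation}
Indeed, elliptic regularity bounds $\|u\|_{(3)}^2$ by $\sum_{j\le2}\|\tilde\chi_0(R^{-2}\Delta)^ju\|^2$, where $\tilde\chi_0$ is a wider cutoff. This function of $t$ and its derivative have bounded integrals over $\RR$, by \eqref{ls} and the local conservation of mass.

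Let $m=n-1$. Take a finite partition of unity $\sum\phi^2=1$ on $\Sigma$, subordinate to charts in which surface measure is Lebesgue measure, and regard each $\phi$ as a function of $y/R$. In a given chart, extend $A_x$ to $y\in\RR^m$ by replacing it with $\tilde\phi A_x+(1-\tilde\phi)I$, where $0\le\tilde\phi\le1$ is a cutoff equal to $1$ near $\supp\phi$. This preserves \eqref{convex}. Replace $c$ by $\tilde\phi c$.

Fix a real even $g\in\mathcal S(\RR^m)$ with $\hat g$ supported in the unit ball and $\|\hat g\|=1$. Let $\omega(\eta)=\omega_0(\eta/R)$, where $\omega_0\in C_c^\infty$ is real and equals $1$ on $\{|\eta|\le C_1+1\}$, and $C_1$ is a large constant. Let $Q$ be the Fourier multiplier in $y$ with symbol $\omega^2*|\hat g|^2$. This symbol equals $1$ for $|\eta|\le C_1R$. Finally, let $\chi_1(x)$ equal $1$ on $[-10,10]$ and be supported in $(-11,11)$.

\begin{theorem}\label{local}
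For large $R$ and each $\phi$,
\begin{align}
\|(1-\chi_1)\chi_0u\|_{L^p_1L^q}&\lesssim\sup_{0\le t\le1}\|u(t)\|_{(3)},\label{outer}\\
\|\chi_1\phi Q\phi u\|_{L^p_1L^q}&\lesssim\sup_{0\le t\le1}\|u(t)\|_{(3)}.\label{inner}
\end{align}
\end{theorem}

This implies Theorem \ref{main}. By \eqref{sumk} and $p\ge2$, the two estimates can be summed over unit time intervals. What is left of $\chi_0u$ is a finite sum of terms $\chi_1\phi u'$, where $u'=(1-Q)\phi\chi_0u$ satisfies the boundary condition on $\RR^m\times\RR_+$. Since $[P,Q]$ and $[P,\phi]$ are bounded from $\|\cdot\|_{(2)}$ to $L^2$, we have $\|Pu'\|\lesssim1$, the norm being taken over all of space-time. Moreover $\|\partial_tu'\|\le4R^2\|u'\|$ and $\|\nabla_yu'\|\ge C_1R\|u'\|$. For $C_1$ large, integration by parts in $\langle Pu',u'\rangle$ gives
$$
R^2\|u'\|^2+\|\nabla u'\|^2\lesssim\|u'\| .
$$
Hence $\|u'\|\lesssim R^{-2}$ and $\|\nabla u'\|\lesssim R^{-1}$. The Sobolev inequality in space and Bernstein's inequality in time now yield
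$$
\|u'\|_{L^pL^q}\lesssim R^{-2}R^{2/p}R^{1-2/p}\le1 .
$$

In the rest of the section we prove Theorem \ref{local}. We normalize $\sup_{0\le t\le1}\|u(t)\|_{(3)}=1$.

\subsection{Local smoothing estimates}
From here on $H^{\pm1/2}$ refers to regularity in the variable $x$ alone. Along with $P$ we consider the model operator
\begin{equation}\label{model}
\cL=i\partial_t+\partial_x^2+\kappa(t)x,\qquad\kappa\in C^\infty([0,1]),\quad\kappa\ge1 .
\end{equation}
\emph{All constants are independent of $\kappa$.} Solutions of the model equation are always smooth and rapidly decreasing in $x$.

\begin{proposition}\label{comm}
Let $\psi\in C_c^\infty(\RR)$ be real and supported in $(x_0,\infty)$. There is an operator $M=\alpha(x)b(D_x)\alpha(x)$ such that smooth functions $w$ supported in $|x|\le2r_0R$ satisfy
\begin{equation}\label{commest}
\|\psi w\|_{L^2_1H^{1/2}}^2\lesssim\sup_{0\le t\le1}\big(\|w\|^2+R^{-2}\|\nabla_yw\|^2\big)+\int_0^1|\langle Pw,Mw\rangle|\,dt .
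\end{equation}
Only the values of $w$ in $x>x_0$ are involved. The operator $M$ is bounded on $L^q$ and on $H^{1/2}$, and its kernel is supported in $|x-x'|\le2$.

For functions of $(t,x)$ the same estimate holds with $\cL$ in place of $P$, without the gradient term or the support condition.
\end{proposition}

\begin{proof}
Take a real even $\varphi\in C_c^\infty(-1,1)$ such that $b(\xi)=\int_0^\xi\hat\varphi^2$ tends to $\pm1$ at $\pm\infty$. Since $i[b(D),x]=b'(D)$, the kernel of $b(D)$ is the principal value of $i(\varphi*\varphi)(x-x')/(x-x')$. Take $\alpha\ge0$ smooth and nondecreasing, zero near $(-\infty,x_0]$, constant for large $x$, and such that $\alpha\alpha'\ge\psi^2$. The mapping properties of $M$ follow.

With $W=\alpha w$,
$$
\frac d{dt}\langle Mw,w\rangle=\langle i[L_x,b(D)]W,W\rangle+2\Im\langle\alpha Pw+2\alpha'w_x+\alpha''w,\,b(D)W\rangle .
$$
The operator $\alpha b(D)\alpha'D$ has principal symbol $\alpha\alpha'|\xi|$. By the sharp G\aa rding inequality, the terms containing $\alpha'$ and $\alpha''$ contribute at least $4\|\psi w\|_{H^{1/2}}^2-C\|w\|^2$.

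Up to $O(\|w\|^2)$, the commutator term equals
$$
-\iint(\varphi*\varphi)(x-x')\Big\langle\frac{A_x-A_{x'}}{x-x'}\nabla_yW(x'),\nabla_yW(x)\Big\rangle\,dx\,dx' .
$$
Write $(\varphi*\varphi)(x-x')=\int\varphi(z-x)\varphi(z-x')\,dz$. On the support of the integrand, the difference quotient is $\partial_zA_z+O(R^{-2})$. So the expression equals
$$
-\int\big\langle\partial_zA_z\,(\varphi*\nabla_yW)(z),(\varphi*\nabla_yW)(z)\big\rangle\,dz+O(R^{-2}\|\nabla_yW\|^2),
$$
and the integral term is nonnegative by \eqref{convex}. Integrating in $t$ gives \eqref{commest}. For $\cL$, the commutator is $\kappa b'(D)\ge0$.
\end{proof}

Because $M$ is bounded on $L^q$, the following consequence holds at the endpoint as well.

\begin{proposition}\label{free}
Let $w$ be a smooth function on $[0,1]\times\Sigma_R\times\RR$, supported in $|x|\le2r_0R$. Suppose $Pw=F_1+F_2$, with $F_2$ supported in $|x|\le12$. Then
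$$
\|w\|_{L^p_1L^q}\lesssim\|w(0)\|+\|F_1\|_{L^1_1L^2}+\|\Lambda F_2\|_{L^2_1H^{-1/2}} .
$$
\end{proposition}

\begin{proof}
By \eqref{Pdef}, $J^{-1/2}w$ solves an inhomogeneous Schr\"odinger equation on $\RR^n$. Let $G$ be a test function with $\|G\|_{L^{p'}_1L^{q'}}=1$, and solve $(i\partial_t+\Delta)v=G$ on $\RR^n$ with $v(1)=0$. Put $w'=\chi_0\Lambda^{-1}J^{1/2}v$. By duality and \eqref{kt}, it suffices to prove $\|\psi w'\|_{L^2_1H^{1/2}}\lesssim1$ for a cutoff $\psi$ equal to $1$ near $[-12,12]$.

We apply \eqref{commest} to $w'$. The supremum is $O(1)$ by \eqref{kt}, and
$$
Pw'=\chi_0\Lambda^{-1}J^{1/2}G-\chi_0[L_x,\Lambda^{-1}]J^{1/2}v+[\partial_x^2,\chi_0]\Lambda^{-1}J^{1/2}v .
$$
Since $\Lambda^{-1}$ and $M$ are bounded on $L^q$, the first term contributes $O(\|v\|_{L^p_1L^q})=O(1)$. The second contributes $O(1)$ because $[L_x,\Lambda^{-1}]=\Lambda^{-1}[\Lambda,L_x]\Lambda^{-1}$ is bounded on $L^2$. The third contributes $O(R^{-1}\|\tilde\chi_0v\|^2_{L^2_1H^{1/2}})$. This is also $O(1)$, since the dilated form of \eqref{ik} gives $\|\tilde\chi_0v\|_{L^2_1H^{1/2}}\lesssim R^{1/2}$.
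\end{proof}

We can now prove \eqref{outer}. Apply \eqref{commest} to $\Lambda\chi_0u$, with $x_0=1$ and $\psi=1$ on $[9,12]$. Since $\|P\Lambda\chi_0u\|\lesssim\|u\|_{(3)}$ on $x>0$, we get
\begin{equation}\label{ucollar}
\|\Lambda[\partial_x^2,\chi_1]u\|_{L^2_1H^{-1/2}}\lesssim\|\psi\Lambda u\|_{L^2_1H^{1/2}}\lesssim1 .
\end{equation}
Then \eqref{outer} is Proposition \ref{free} for $w=(1-\chi_1)\chi_0u$.

We also record a consequence for the model equation. Its sources will have the form $F=F_1+F_2$, where both terms are smooth and compactly supported and $F_2$ is supported in $10\le x\le11$. Set
$$
\|F\|_*=\|F_1\|_{L^2_1L^2}+\|F_2\|_{L^2_1H^{-1/2}} .
$$
If $\cL v=F$ on the line and $\psi\in C_c^\infty(\RR)$, then
\begin{equation}\label{1dls}
\|v\|_{L^\infty_1L^2}+\|\psi v\|_{L^2_1H^{1/2}}\lesssim\|v(0)\|+\|F\|_* .
\end{equation}
To see this, enlarge $\psi$ so that it equals $1$ on $[7,14]$. Then $\langle F_2,v\rangle$ and $\langle F_2,Mv\rangle$ are $O(\|F_2\|_{H^{-1/2}}\|\psi v\|_{H^{1/2}})$. Combine \eqref{commest} with $\frac d{dt}\|v\|^2=2\Im\langle F,v\rangle$ and absorb. The same proof applies on $x>0$ under either boundary condition, provided $\psi\in C_c^\infty(0,\infty)$.

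\subsection{The wave packet transform}\label{wp}
Fix one chart and define
$$
a(y,\eta)=\langle A_0\eta,\eta\rangle,\qquad k(y,\eta)=-\langle\partial_xA_x|_{x=0}\,\eta,\eta\rangle\ge0 .
$$
For $|\eta|\lesssim R$, the second derivatives of $a$ and the first derivatives of $k$ are $O(1)$, although $k$ itself may be as large as $R$. Let $(y_t,\eta_t)$ be the Hamilton flow of $a$ starting at $(y,\eta)$. It preserves measure, and $|\eta_t|\approx|\eta|$.

By a \emph{packet} we mean a function $e^{i\eta_t\cdot(z-y_t)}\rho(z-y_t)$ of $z\in\RR^m$ that is supported in the chart and vanishes unless $|\eta_t|\lesssim R$. Here $\rho$ may depend on all the parameters, but must stay in a bounded subset of $\mathcal S(\RR^m)$. At a fixed time, the inner product of two packets is $O(\langle(y_t-y'_t,\eta_t-\eta'_t)\rangle^{-N})$ for every $N$. By Schur's test, superposition of a family of packets is therefore bounded from $L^2(dy\,d\eta)$ to $L^2(\Sigma_R)$. Note also that $\Lambda$ maps packets to packets.

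Consider the packets
$$
h(t,z;y,\eta)=\omega(\eta_t)\,\phi(z/R)\,e^{ita(y,\eta)}e^{i\eta_t\cdot(z-y_t)}g(z-y_t).
$$
We claim that for $|x|\le12$, with $L_x$ acting in $z$,
\begin{equation}\label{packet}
(i\partial_t-L_x)h=x\,k(y_t,\eta_t)\,h+\text{a packet}.
\end{equation}
Derivatives falling on $\omega$ or $\phi$ produce packets, so we may ignore these two factors. Write $g_{y,\eta}(z)=e^{i\eta\cdot(z-y)}g(z-y)$. Expand the coefficients of $L_x$ about $z=y$, $x=0$. Modulo packets,
\begin{align*}
L_xg_{y,\eta}&=\big(a-xk+a_y\cdot(z-y)+a_\eta\cdot(D_z-\eta)\big)g_{y,\eta}\\
&=\big(-a-xk+i(a_\eta\cdot\partial_y-a_y\cdot\partial_\eta)\big)g_{y,\eta},
\end{align*}
where we used $\eta\cdot a_\eta=2a$. Since $a$ is constant along the flow, \eqref{packet} follows.

Define $\cT(t)f(y,\eta)=\langle f,h(t,\cdot\,;y,\eta)\rangle$. For each $(y,\eta)$, let $\cL$ be the operator \eqref{model} with
$$
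\kappa(t)=1+k(y_t,\eta_t).
$$
By \eqref{packet} and Plancherel's theorem, for $|x|\le12$,
\begin{equation}\label{inter}
P\cT^*=\cT^*\cL+\cR^*,\qquad\cT P=\cL\cT+\cR,\qquad\cT^*\cT=\phi Q\phi .
\end{equation}
Here $\cR^*=\cR(t,x)^*$ is a superposition of packets. In particular $\Lambda\cT^*$ and $\Lambda\cR^*$ are uniformly bounded on $L^2$.

Define $p_1>p$ by $2/p_1=m\vartheta$. We recall the estimate of Burq--G\'erard--Tzvetkov \cite{BGTcpt} on the closed manifold $\Sigma$: solutions of frequency $O(N)$ satisfy the $L^2\to L^{p_1}L^q$ bound on time intervals of length $N^{-1}$. Summing over dyadic $N\ge\lambda$ and dilating gives $\|e^{it\Delta_{\Sigma_R}}f\|_{L^{p_1}_1L^q}\lesssim\|\Lambda f\|$. Now let $f\in L^2(\RR^{2m})$ be independent of $t$. Then $(i\partial_t-L_0)\cT^*f=\cR(t,0)^*f$. Duhamel's formula and H\"older's inequality give
\begin{equation}\label{tang}
\|\cT^*f\|_{L^p(I;L^q(\Sigma_R))}\lesssim|I|^{\vartheta/2}\|f\|
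\end{equation}
for every interval $I\subset[0,1]$.

\subsection{A boundary estimate for the model equation}
The next proposition is the key step. No boundary condition is imposed in it.

\begin{proposition}\label{bdry}
If $\cL v=F$ on $[0,1]\times\RR$, then
$$
\Big|\int_0^1(v_x\bar v)(t,0)\,dt\Big|\lesssim\big(\|v(0)\|+\|F\|_*\big)^2 .
$$
\end{proposition}

For constant $\kappa$ the natural length is the Airy scale $\kappa^{-1/3}$. In general we use the positive solution $\delta(t)$ of
\begin{equation}\label{ode}
\delta''+\delta^{-3}=\kappa,\qquad\delta'(0)=\delta'(1)=0 .
\end{equation}
A solution with $(\max\kappa)^{-1/3}\le\delta\le1$ exists, since these two constants are a subsolution and a supersolution. It satisfies
\begin{equation}\label{slow}
|\delta\delta'|\le1 .
\end{equation}
Indeed, $E=\delta'^2-\delta^{-2}$ is negative wherever $\delta'=0$, and $E'=2\kappa\delta'$. On a maximal interval where $\delta'>0$, $E$ is at most its value at the right endpoint. On one where $\delta'<0$, it is at most its value at the left endpoint. Hence $E<0$ everywhere.

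Let $\cD_tv(X)=\delta(t)^{1/2}v(\delta(t)X)$ and $d\sigma=\delta^{-2}dt$. We first control low frequencies at the scale $\delta$, using the norm
$$
\|v\|_Z^2=\int_0^1\|\cD_tv(t)\|_{W^{-8,8}(\RR)}^2\,d\sigma,\qquad\|h\|_{W^{-8,8}}=\|\langle D\rangle^{-8}h\|_{L^8}.
$$
With respect to $dt\,dx$, the dual norm is given by $\|G\|_{Z^*}^2=\int_0^1\|\delta^2\cD_tG\|^2_{W^{8,8/7}}\,d\sigma$.

We need the propagator $\mathcal U(t,s)$ of $\cL$. For $\tau=t-s>0$ its kernel is
\begin{equation}\label{kernel}
(4\pi i\tau)^{-1/2}\exp i\Big(\frac{(x-x')^2}{4\tau}+\mu_1x+\mu_2x'+\gamma(t,s)\Big).
\end{equation}
Here $\gamma$ is real, $\mu_1=\tau^{-1}\int_s^t(t'-s)\kappa(t')\,dt'\ge0$, and $\mu_1+\mu_2=\mu:=\int_s^t\kappa$. On the Fourier side, $\mathcal U(t,s)$ is translation by $\mu$ times a factor of modulus one.

\begin{lemma}\label{Zlem}
If $\cL v=F$ on $[0,1]\times\RR$, then $\|v\|_Z\lesssim\|v(0)\|+\|F\|_*$.
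\end{lemma}

\begin{proof}
Let $\delta_-\le\delta_+$ be the two numbers $\delta(t)$, $\delta(s)$. Consider
$$
\langle D\rangle^{-8}\cD_t\,\mathcal U(t,s)\,\cD_s^{-1}\langle D\rangle^{-8}.
$$
By the Fourier description of $\mathcal U$, its norm on $L^2$ is $O(\langle\delta_-\mu\rangle^{-8})$. Its norm from $L^1$ to $L^\infty$ is $O((\delta_-\delta_+)^{1/2}|t-s|^{-1/2})$ by \eqref{kernel}. That norm is also $O((\delta_-/\delta_+)^{1/2})$, by taking absolute values on the Fourier side. Furthermore, \eqref{ode} and \eqref{slow} give $|\mu-\int_s^t\delta^{-3}|\le2/\delta_-$. By interpolation, the norm $K(t,s)$ from $L^{8/7}$ to $L^8$ satisfies
$$
K(t,s)\lesssim\Big(\frac{\delta_-\delta_+}{|t-s|+\delta_+^2}\Big)^{3/8}\Big\langle\delta_-\int_s^t\delta^{-3}\Big\rangle^{-2}.
$$

We claim that $K$ is the kernel of a bounded operator on $L^2(d\sigma)$. Let $E_j=\{t:2^{-j-1}<\delta(t)\le2^{-j}\}$. By symmetry it suffices to consider $s\in E_j$ and $t\in E_l$ with $N=2^{l-j}\ge1$. Let $w_j$ and $w_l$ be the $\sigma$-measures of the parts of $E_j$ and $E_l$ between $s$ and $t$. Then
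$$
4^j|t-s|\gtrsim w_j,\qquad2^{-l}\Big|\int_s^t\delta^{-3}\Big|\gtrsim w_l+w_j/N,
$$
and so $K(t,s)\lesssim N^{-3/8}\langle w_j\rangle^{-3/8}\langle w_l+w_j/N\rangle^{-2}$. Using $w_l$ and $w_j$ as integration variables, we find
$$
\int_{E_l}K\,d\sigma(t)\lesssim N^{-3/8},\qquad\int_{E_j}K\,d\sigma(s)\lesssim N^{-3/8}N^{5/8}=N^{1/4}.
$$
By Schur's test this block has norm $O(N^{-1/16})$. Summing over $l-j$ proves the claim.

Now let $G$ be a test function with $\|G\|_{Z^*}=1$, and solve $\cL w=G$, $w(1)=0$. The claim gives $\|w\|_Z\lesssim1$. Hence $\|w(t)\|^2\le2\int_0^1|\langle G,w\rangle|\,dt\lesssim1$. The operator $M$ of Proposition \ref{comm} is bounded on $Z$, because
$$
\cD_tM\cD_t^{-1}=\alpha(\delta X)\,b(D/\delta)\,\alpha(\delta X)
$$
is uniformly bounded on $W^{-8,8}$ for $\delta\le1$. Thus \eqref{commest} gives $\|\psi w\|_{L^2_1H^{1/2}}\lesssim1$ for any fixed cutoff $\psi$. Consequently
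$$
\Big|\int_0^1\langle v,G\rangle\,dt\Big|\le|\langle v(0),w(0)\rangle|+\Big|\int_0^1\langle F,w\rangle\,dt\Big|\lesssim\|v(0)\|+\|F\|_* .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{bdry}]
Normalize $\|v(0)\|+\|F\|_*=1$ and put $V=\cD_tv$. Fix a real $\psi\in C_c^\infty(-4,4)$ equal to $1$ on $[-3,3]$. We first show that
\begin{equation}\label{dcollar}
\int_0^1\|\psi V\|_{H^{1/2}}^2\,d\sigma\lesssim1 .
\end{equation}
Let $\beta(X)=\exp\int_{-\infty}^X\psi^2$ and $W=\beta(x/\delta)v$. Then
$$
\frac d{dt}\langle\sgn(D)W,W\rangle=\frac\kappa\pi|\hat W(t,0)|^2+2\Im\langle\cL W,\sgn(D)W\rangle .
$$
With $Y=\psi\beta V$, a direct computation gives
$$
\cD_t\big(\cL W-\beta(x/\delta)F\big)=\delta^{-2}\,\psi\,\big(2\partial_X-\psi^2-i\delta\delta'X\big)Y .
$$
We pair this with $\sgn(D)\beta V$ and use
$$
\psi\sgn(D)\beta V=\sgn(D)Y+[\psi,\sgn(D)]\beta V .
$$
The kernel of the commutator is a multiple of $(\psi(X)-\psi(X'))/(X-X')$. For $|X|\le4$, this function and all its derivatives are $O(\langle X'\rangle^{-1})$. The commutator therefore maps $W^{-8,8}$ to $H^1(-4,4)$. Also $\|Y\|\le\epsilon\|Y\|_{H^{1/2}}+C_\epsilon\|V\|_{W^{-8,8}}$. Using \eqref{slow}, we obtain
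$$
\frac d{dt}\langle\sgn(D)W,W\rangle\ge\delta^{-2}\big(\|Y\|_{H^{1/2}}^2-C\|V\|_{W^{-8,8}}^2\big)-2\big|\langle\beta(x/\delta)F,\sgn(D)W\rangle\big| .
$$
The last term has bounded integral by \eqref{1dls}, because $\beta(x/\delta)$ is constant for $x\ge4$ and $\sgn(D)$ is pseudolocal. Lemma \ref{Zlem} now gives \eqref{dcollar}.

Write $e(t)=\delta^{-2}\|\psi V\|_{H^{1/2}}^2+\|F_1(t)\|$, so that $\int_0^1e\,dt\lesssim1$. Let $\mathsf m(t)=\int\psi_1|V|^2\,dX$, where $\psi_1\ge0$ equals $1$ on $[-2,2]$ and is supported in $(-3,3)$. The local conservation of mass and \eqref{slow} give $|\mathsf m'|\lesssim e$. By \eqref{ode} and an integration by parts,
\begin{equation}\label{kmass}
\int_0^1\kappa\delta\,\mathsf m\,dt=\int_0^1\big(\delta^{-2}\mathsf m-\delta'^2\mathsf m-\delta\delta'\mathsf m'\big)\,dt\lesssim1 .
\end{equation}

Finally, let $\psi_2\in C_c^\infty(-2,2)$ equal $1$ near $0$. Put $\check v(t,x)=v(t,-x)$ and
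$$
\mathcal I(t)=\int_0^\infty\psi_2(x/\delta)\,v\,\overline{\check v}\,dx .
$$
This quantity is bounded by \eqref{1dls}. The equation gives
$$
\partial_t(v\overline{\check v})=i\partial_x\big(v_x\overline{\check v}-v\overline{\check v_x}\big)+2i\kappa x\,v\overline{\check v}-iF\overline{\check v}+iv\overline{\check F}.
$$
At $x=0$ we have $v_x\overline{\check v}-v\overline{\check v_x}=2\Re(v_x\bar v)$. The terms in which a derivative falls on $\psi_2(x/\delta)$ are $O(e)$, and $F_2$ does not contribute. Hence
$$
\mathcal I'(t)=-2i\Re(v_x\bar v)(t,0)+O(e+\kappa\delta\,\mathsf m).
$$
Together with \eqref{kmass}, this bounds the real part of the integral in the proposition. The imaginary part is bounded by \eqref{1dls} and the identity
$$
\frac d{dt}\int_0^\infty|v|^2\,dx=2\Im(v_x\bar v)(t,0)+2\Im\int_0^\infty F\bar v\,dx .\qedhere
$$
\end{proof}

\subsection{The free/outgoing decomposition}
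We now impose the boundary condition. The difference between the solution and a free wave is outgoing, and it is much better behaved on complex rays than on the real axis.

\begin{proposition}\label{scale}
Let $U\in C_c^\infty([0,1]\times\RR)$ satisfy $U(t,0)=0$ or $U_x(t,0)=0$, and suppose $\cL U=F$ for $x\ge0$. Let $v$ solve $\cL v=F$ on the whole line with $v(0)=U(0)$. Then $z=U-v$ extends from $x\ge0$ to a solution of
\begin{equation}\label{zeq}
iz_t+z''+\kappa\zeta z=0
\end{equation}
that is holomorphic for $0<\arg\zeta<\pi/2$ and rapidly decreasing on each such ray. For $0<\theta\le\pi/4$,
\begin{equation}\label{ray}
\theta\int_0^1\!\!\int_0^\infty\big(|z'|^2+\kappa\rho|z|^2\big)(t,\rho e^{i\theta})\,d\rho\,dt\lesssim\big(\|U(0)\|+\|F\|_*\big)^2 .
\end{equation}
\end{proposition}

\begin{proof}
The function $\cL(U-v)$ is smooth, compactly supported and zero for $x\ge0$. Also $z(0)=0$. In Duhamel's formula for $z$ we may therefore take $x'\le0$ in the kernel \eqref{kernel}. Replace $x$ by a point $\zeta$ of the closed first quadrant. Since $\mu_1\ge0$ and $\tau\le1$, the kernel is $O(\tau^{-1/2}e^{-\Im(\zeta^2)/4})$. On the kernel, $\partial_\zeta$ acts as $i\mu-\partial_{x'}$, so we can integrate by parts in $x'$.

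It follows that $z$ is holomorphic in the open quadrant, and that all its $\zeta$-derivatives are continuous on the closed quadrant and $O(e^{-\Im(\zeta^2)/4})$. The constants here may depend on $\kappa$ and $U$, but are only used qualitatively. The time integrated form of \eqref{zeq} holds on the positive axis, and hence throughout the quadrant.

Put $z_\theta(t,\rho)=z(t,\rho e^{i\theta})$. It satisfies
$$
\partial_tz_\theta=ie^{-2i\theta}\partial_\rho^2z_\theta+ie^{i\theta}\kappa\rho z_\theta .
$$
Multiply by $\bar z_\theta$, integrate and take real parts:
\begin{equation}\label{energy}
\begin{aligned}
\tfrac12\|z_\theta(1)\|^2+\int_0^1\big(\sin2\theta\,\|\partial_\rho z_\theta\|^2+\kappa\sin\theta\,\|\rho^{1/2}z_\theta\|^2\big)\,dt\qquad&\\
=-\Re\Big(ie^{-i\theta}\int_0^1(z_x\bar z)(t,0)\,dt\Big)&.
\end{aligned}
\end{equation}
Either boundary condition gives $U_x\bar U=0$ at $x=0$. Thus, at $x=0$,
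$$
z_x\bar z=v_x\bar v-U_x\bar v-v_x\bar U .
$$
The integral of the first term is controlled by Proposition \ref{bdry}. One of the other two terms vanishes identically. The integral of the remaining one is controlled by Green's identity
$$
\frac d{dt}\int_0^\infty U\bar v\,dx=-i(U_x\bar v-U\bar v_x)(t,0)-i\int_0^\infty(F\bar v-U\bar F)\,dx,
$$
together with \eqref{1dls} for $v$ on the line and for $U$ on the half line. Now \eqref{ray} follows from \eqref{energy}.
\end{proof}

The function $\overline{U(1-t,x)}$ solves a problem of the same type, with coefficient $\kappa(1-t)$. So if $v$ is determined instead by $v(1)=U(1)$, the proposition holds in the fourth quadrant, with $\|U(1)\|$ in place of $\|U(0)\|$.

\subsection{Proving the Strichartz estimates}
It remains to prove \eqref{inner}. We need one more lemma, which converts the quantities in \eqref{ray} into a Strichartz norm. Its proof is a step function approximation like the one used for spaces of bounded $2$-variation in \cite{KoT}.

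\begin{lemma}\label{embed}
Let $r\in2^{\mathbb Z}$, and set $d=r^{-2}+\kappa r$, a function of $(t,y,\eta)$. If $w\in C^1([0,1];L^2(\RR^{2m}))$ and
$$
E=\int_0^1\!\!\iint\big(d|w|^2+d^{-1}|w_t|^2\big)\,dy\,d\eta\,dt,
$$
then $\|\cT^*w\|_{L^p_1L^q(\Sigma_R)}\lesssim r^\vartheta E^{1/2}$.
\end{lemma}

\begin{proof}
Fix $(y,\eta)$ and an interval $I$, and let $E_I=\int_I(d|w|^2+d^{-1}|w_t|^2)\,dt$. If $\int_Id\ge1$, then
$$
\sup_I|w|^2\le\inf_I|w|^2+2\int_I|w||w_t|\le2E_I .
$$
If $\int_Id\le1$, then $(\int_I|w_t|)^2\le E_I$. In both cases the oscillation of $w$ on $I$ is $O(E_I^{1/2})$. The first case always occurs when $|I|=\ell_0:=\min(1,r^2)$.

Divide $[0,1]$ into intervals of length $\ell_j=2^{-j}\ell_0$. Let $w_j$ be the step function that takes on each interval the value of $w$ at its left endpoint, and put $w_{-1}=0$. Integrating the bounds above in $(y,\eta)$ gives
$$
\sum_{|I|=\ell_j}\big\|(w_j-w_{j-1})|_I\big\|_{L^2(\RR^{2m})}^2\lesssim E\qquad(j\ge0).
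$$
By \eqref{tang} and $p\ge2$, we get $\|\cT^*(w_j-w_{j-1})\|_{L^p_1L^q}\lesssim\ell_j^{\vartheta/2}E^{1/2}$. Sum in $j$.
\end{proof}

Let $U=\cT\chi_1u$. For each $(y,\eta)$ it satisfies the boundary condition. By \eqref{inter}, $\cL U=F_1+F_2$ on $x\ge0$, where
$$
F_1=\cT\chi_1Pu-\cR\chi_1u,\qquad F_2=\cT[\partial_x^2,\chi_1]u .
$$
Extend $U$ and $F_1$ to $x<0$ by a Seeley extension operator, which preserves smoothness and compact support and is bounded on $L^2$. By \eqref{ucollar},
\begin{equation}\label{data}
\iint\big(\|U(0)\|^2+\|U(1)\|^2+\|F\|_*^2\big)\,dy\,d\eta\lesssim1 .
\end{equation}
For $j=0,1$, let $v^j$ solve $\cL v^j=F$ on the line with $v^j(j)=U(j)$, and put $z^j=U-v^j$.

Let $\Pi_\pm$ be the Fourier projections onto $\pm D_x>0$, and let $1_+$ be the indicator function of $x>0$. Take $\chi_2\in C_c^\infty(-12,12)$ equal to $1$ on $[-11,11]$. Since $\cT^*\cT=\phi Q\phi$,
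\begin{equation}\label{split}
1_+\chi_1\phi Q\phi u=\Pi_-1_+\chi_2\cT^*(v^0+z^0)+\Pi_+1_+\chi_2\cT^*(v^1+z^1).
\end{equation}

We begin with the free waves. By \eqref{inter},
$$
P\cT^*\chi_2v^j=\big(\cT^*\chi_2F_1+\cR^*\chi_2v^j\big)+\cT^*\big(F_2+[\partial_x^2,\chi_2]v^j\big).
$$
Recall that $\Lambda\cT^*$ is bounded. So \eqref{1dls}, \eqref{data} and Proposition \ref{free} give $\|\cT^*\chi_2v^j\|_{L^p_1L^q}\lesssim1$. Since $\Pi_\pm1_+$ is bounded on $L^q$, the terms of \eqref{split} containing $v^j$ satisfy the required bound.

We turn to $z=z^0$. We claim that for some fixed $C$ and all $0<\theta\le\pi/8$,
\begin{equation}\label{raystr}
\|\cT^*z(t,\rho e^{i\theta})\|_{L^p_1L^q(\Sigma_R\times\RR_+)}\lesssim\theta^{-C},
\end{equation}
where $\rho$ is the variable in $\RR_+$. Below, the value of $C$ may increase from line to line. Put $w=\zeta z'$. Then
$$
z(t,\rho e^{i\theta})=-\int_\rho^\infty w(t,\rho'e^{i\theta})\,\frac{d\rho'}{\rho'} .
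$$
By Hardy's inequality in $L^q$, it is enough to prove \eqref{raystr} for $w$.

For $r\in2^{\mathbb Z}$ define
\begin{align*}
B_r&=\{r/2<|\zeta|<4r,\ 3\theta/4<\arg\zeta<3\theta/2\},\\
B_r^*&=\{r/4<|\zeta|<8r,\ \theta/2<\arg\zeta<2\theta\},
\end{align*}
and, with $dA$ denoting area measure in $\zeta$,
$$
c_r^2=r^{-1}\iint\!\!\int_0^1\!\!\int_{B_r^*}\big(|z'|^2+\kappa r|z|^2\big)\,dA\,dt\,dy\,d\eta .
$$
Integrating \eqref{ray} over the angle and using \eqref{data} shows that $\sum_rc_r^2\lesssim1$.

By \eqref{zeq}, $w_t=i(\zeta z'''+\kappa\zeta z+\kappa\zeta w)$. With $d=r^{-2}+\kappa r$ and $\zeta\in B_r$, it follows that
$$
d|w|^2+d^{-1}|w_t|^2\lesssim|z'|^2+r^4|z'''|^2+\kappa r\big(|z|^2+r^2|z'|^2\big).
$$
By Cauchy's estimates, the integral of the right side in $(t,y,\eta)$ is $O(\theta^{-C}c_r^2/r)$. Lemma \ref{embed} then gives
$$
\|\cT^*w(\cdot,\zeta)\|_{L^p_1L^q(\Sigma_R)}\lesssim\theta^{-C}r^{\vartheta-1/2}c_r,\qquad\zeta\in B_r .
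$$
The function $\cT^*w$ is holomorphic in $\zeta$. By the mean value property,
$$
\sup_{r\le\rho\le2r}\|\cT^*w(t,\rho e^{i\theta})\|_{L^q(\Sigma_R)}\lesssim(\theta r)^{-2}\int_{B_r}\|\cT^*w(t,\zeta)\|_{L^q(\Sigma_R)}\,dA .
$$
Therefore
$$
\|\cT^*w(t,\rho e^{i\theta})\|_{L^p_1L^q(\Sigma_R\times[r,2r])}\lesssim\theta^{-C}r^{1/q+\vartheta-1/2}c_r=\theta^{-C}c_r .
$$
Since $p,q\ge2$, these bounds can be square summed in $r$. This proves \eqref{raystr}.

It remains to return to the real axis. Write $H=\cT^*z$. For $x>0$,
$$
\Pi_-(1_+\chi_2H)(x)=\frac1{2\pi i}\int_0^\infty\frac{\chi_2(x')H(x')}{x-i0-x'}\,dx' .
$$
The pole lies below the real axis, while $H$ is holomorphic above it. Let $\tilde\chi_2$ be a compactly supported almost analytic extension of $\chi_2$, so that $|\bar\partial\tilde\chi_2|\lesssim|\Im\zeta|^N$ for every $N$. Apply Stokes' theorem in the sector $0<\arg\zeta<\pi/8$. Since $|x-\rho e^{i\theta}|\gtrsim\theta(x+\rho)$, we obtain
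$$
|\Pi_-(1_+\chi_2H)(x)|\lesssim\int_0^\infty\frac{|H(\rho e^{i\pi/8})|}{x+\rho}\,d\rho+\int_0^{\pi/8}\theta^{N-1}\int_0^\infty\frac{|H(\rho e^{i\theta})|}{x+\rho}\,d\rho\,d\theta .
$$
The kernel $(x+\rho)^{-1}$ is bounded on $L^q(\RR_+)$. Taking $N>C$ and using \eqref{raystr}, we conclude that
$$
\|\Pi_-1_+\chi_2\cT^*z^0\|_{L^p_1L^q(\{x>0\})}\lesssim1 .
$$
The same argument in the fourth quadrant bounds $\Pi_+1_+\chi_2\cT^*z^1$. All four terms of \eqref{split} have now been estimated. This proves \eqref{inner}, and with it Theorems \ref{local} and \ref{main}. \qed

\section{Necessity of convexity}
We prove Theorem \ref{nec}. The derivation of \eqref{packet} did not use the sign of $k$. By hypothesis, we can choose a chart, a number $t_0>0$ independent of $R$, and a point $(y,\eta)$ with $|\eta|=R$, such that for $0\le t\le t_0$ the following hold: $\omega(\eta_t)=1$, the cutoff $\phi$ equals $1$ near $y_t/R$, and $-k(y_t,\eta_t)\approx R$. Put $\varsigma(t)=|k(y_t,\eta_t)|^{1/3}$. Then $\varsigma\approx R^{1/3}$ and $|\varsigma'|\lesssim\varsigma$.

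Let $-a_0$ be a zero of $\operatorname{Ai}$ in the Dirichlet case, and a zero of $\operatorname{Ai}'$ in the Neumann case. The function
$$
v(t,x)=\exp\Big(-ia_0\int_0^t\varsigma^2\Big)\,\varsigma^{1/2}\operatorname{Ai}(\varsigma x-a_0)
$$
satisfies the boundary condition. By Airy's equation,
$$
\big\|(i\partial_t+\partial_x^2+k(y_t,\eta_t)x)v\big\|_{L^2(\RR_+)}\lesssim1 .
$$
Let $w=\chi_1(x)\,v(t,x)\,h(t,\cdot\,;y,\eta)$. It satisfies the boundary condition, and $\|w\|_{(1)}\lesssim1$. By \eqref{packet} and the exponential decay of $\operatorname{Ai}$, we have $\|(i\partial_t+\Delta)w\|\lesssim1$ for $0\le t\le t_0$. On the other hand, $\|w(t)\|_{L^q}\approx R^{\vartheta/3}$.

If the critical estimate held, then Duhamel's formula and scale invariance would give $\|w\|_{L^p([0,t_0];L^q)}\lesssim1$. This is false for large $R$, because $\vartheta>0$. \qed

\appendix
\section{Remarks on local smoothing at low frequencies}
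For completeness we prove \eqref{ls} for bounded frequencies, for both boundary conditions and all $n\ge2$. The argument is classical. By Stone's formula and \cite{Kato}, it suffices to show that
$$
|\Im\langle G,w\rangle|\lesssim\|G\|^2,\qquad w=(-\Delta-k^2-i0)^{-1}G,
$$
uniformly for $k$ in a bounded subset of $(0,\infty)$. Here $G$ is supported in a fixed ball $B$ of radius $\rho$ that contains $\K$ in its interior. By the limiting absorption principle, only small $k$ need be considered.

The outgoing Dirichlet to Neumann map on $\partial B$ acts on spherical harmonics of degree $l$ as multiplication by
$$
\nu_l=\partial_\rho\log\big(\rho^{1-n/2}H^{(1)}_{l+n/2-1}(k\rho)\big).
$$
By Nicholson's formula \cite{Wat}, the modulus of the Hankel function decreases with its argument and increases with its order. The Wronskian relation gives $\Im\nu_l=2/(\pi\rho\,|H^{(1)}_{l+n/2-1}(k\rho)|^2)$. Hence $\Re\nu_l\le0$ and $0<\Im\nu_l\le\Im\nu_0$.

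Put $\epsilon=-\Re\nu_0$. As $k\to0$, we have $\epsilon\approx1$ if $n\ge3$ and $\epsilon\approx|\log k|^{-1}$ if $n=2$. In both cases $\Im\nu_0\lesssim\epsilon^2$. Let $w_l$ be the degree $l$ component of $w|_{\partial B}$. Green's formula on $B\cap\Omega$ reads
$$
\langle G,w\rangle=\|\nabla w\|^2-k^2\|w\|^2-\sum_l\nu_l\|w_l\|^2 .
$$
The real part, Poincar\'e's inequality and $k^2\ll\epsilon$ give $\epsilon\|w\|_{H^1(B\cap\Omega)}\lesssim\|G\|$. The imaginary part then gives
$$
|\Im\langle G,w\rangle|\lesssim\epsilon^2\|w\|_{L^2(\partial B)}^2\lesssim\|G\|^2 .
$$

\end{document}
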